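\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Finite type invariants and conjugacy of braids]{Finite type invariants separate the conjugacy classes of braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conjugation-invariant rational Vassiliev invariants of braids separate the conjugacy classes of the braid group, for any number of strands. In particular, two pure braids are conjugate as soon as they are conjugate in the Malcev completion, or in all finite $p$-quotients for one prime $p$. It follows that the fractional Dehn twists of Massuyeau and Turaev create no new conjugacies between braids.
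\end{abstract}

\maketitle

\section{Introduction}

A torsion-free nilpotent group embeds in its Malcev completion, where one can extract roots. Distinct elements stay distinct, but distinct conjugacy classes may merge. For instance, in the integral Heisenberg group with generators $x,y$ and central commutator $z$, the elements $x^2$ and $x^2z$ are not conjugate, and a square root of $y$ conjugates one to the other. We show in this paper that this never happens in the pure braid group $P_n$.

The question comes from the theory of generalized Dehn twists. Building on the logarithm formula of N.~Kawazumi and Y.~Kuno \cite{KK}, G.~Massuyeau and V.~Turaev \cite{MT} included the Dehn twist about any simple closed curve $C$ on a surface in a canonical one-parameter group $(t_{k,C})_{k\in\QQ}$ of automorphisms of the Malcev completion of the fundamental group. These fractional twists generate a group that is accessible to linear algebra, one degree at a time. One would like to know how much topology survives when mapping classes are considered up to conjugation by this group. For a disk with holes, we prove that nothing is lost.

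Our main result is best stated in terms of finite type invariants. The group $P_n$ is residually torsion-free nilpotent \cite{FR}, and Vassiliev invariants separate the elements of the braid group $B_n$, see \cite{Ko,BN}. Closed braids in the solid torus, however, correspond to conjugacy classes in $B_n$, so that only the conjugation-invariant Vassiliev invariants apply to them. We prove that \emph{for all $n$, any two non-conjugate elements of $B_n$ are distinguished by a conjugation-invariant $\QQ$-valued Vassiliev invariant} (Theorem \ref{braids}). This is the analogue for closed braids of Vassiliev's conjecture for knots. The same holds for $P_n$. As a consequence, $P_n$ is conjugacy separable in its finite $p$-quotients for every prime $p$, and $B_n$ is conjugacy separable.

For $n\leq 3$ these statements reduce to facts about free groups, and we know of no earlier case of the main result with $n\geq 4$. Conjugacy $p$-separability is known for surface groups \cite{Pa} and right-angled Artin groups \cite{To}. For mapping classes, the closest results known to us use all finite quotients of the surface group. Y.~Liu \cite{Li} proved that the actions on these quotients determine the conjugacy class up to finitely many possibilities; see \cite{Xu} for recent work on the profinite rigidity of hyperbolic 3-manifold groups. Such methods rely on arbitrary finite covers, which rational nilpotent data do not see.

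We use periodic points instead. The main tool is an operator $R$ that takes a braid to the signed sum of the braids obtained by adding one fixed point as a new strand. It is a trace of Fox derivatives, and for this reason it respects finite type invariants and can be iterated. Its terms have signs, and the first difficulty is to show that they do not cancel. Once this is done, we obtain a bijection between the periodic points of two pseudo-Anosov braids with the same invariants, and this bijection preserves linking numbers. The second difficulty is that the bijection comes with no continuity. We show that linking numbers recognize the orbits that stay near one fixed point except for a few excursions. Such orbits spell words in the fundamental group of the mapping torus, and comparing the words produces the conjugating braid.

Several ingredients are borrowed. The Fox formula for fixed points is due to E.~Fadell and S.~Husseini \cite{FH}, the matrices in it are those of the Long--Moody construction \cite{Lo}, and B.~Jiang and H.~Zheng \cite{JZ} gave a trace formula for braids with several added strands. Cancellation in Lefschetz sums over nilpotent quotients was studied by A.~Hadari \cite{Ha}. Our elimination of twins resembles a device from graph theory \cite{Lv}, and the quadrilaterals of Lemma \ref{kite} are those of D.~Fried \cite{Fr}.

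Sections \ref{poly} and \ref{spheres} contain the algebraic preliminaries and the definition of $R$. Sections \ref{dynamics}--\ref{conjugacy} form the dynamical part of the paper and end with the conjugacy theorem for marked spheres. In Section \ref{applications} we return to braids and to generalized Dehn twists. An appendix deals with certain long words in free groups.

\section{Polynomial class functions}\label{poly}

In this section $\Gamma$ is a group and $I$ is the augmentation ideal of $\QQ[\Gamma]$. Functions on $\Gamma$ are extended to $\QQ[\Gamma]$ by linearity.

\subsection{The relation $\approx$}\label{relation}
A function $\chi:\Gamma\to\QQ$ is \emph{polynomial} if $\chi(I^d)=0$ for some $d$. Two elements (or conjugacy classes) $a,b$ of $\Gamma$ are \emph{equivalent}, written $a\approx b$, if $\chi(a)=\chi(b)$ for all polynomial class functions $\chi$.

The comultiplication $g\mapsto g\otimes g$ carries $I^d$ into $\sum_i I^i\otimes I^{d-i}$. Hence a product of polynomial functions is polynomial. For the same reason, if $\chi$ is polynomial, then so is
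\begin{equation}\label{product}
g\longmapsto \chi\big(\alpha_1(g)\cdots\alpha_m(g)\,c\big)
\end{equation}
for any endomorphisms $\alpha_1,\dots,\alpha_m$ of $\Gamma$ and any $c\in\Gamma$.

\begin{lemma}\label{basic}
{\rm (i)} If $a\approx b$, then $a^m\approx b^m$ for all $m\geq 1$, the images of $a,b$ under any homomorphism are equivalent, and their images under any homomorphism to $\ZZ$ are equal.

{\rm (ii)} If all polynomial class functions vanish on $\sum_i k_ia_i\in\QQ[\Gamma]$, where $k_i\in\QQ$ and $a_i\in\Gamma$, then the sum of the $k_i$ over each equivalence class is zero.

{\rm (iii)} If $\chi$ is polynomial and $a_1,\dots,a_r\in\Gamma$, then $\chi(a_1^{n_1}\cdots a_r^{n_r})$ is a polynomial in $(n_1,\dots,n_r)\in\ZZ^r$.
\end{lemma}

\begin{proof}
Claim (i) follows from \eqref{product} and the definitions. The polynomial class functions form a unital algebra separating the equivalence classes. They therefore take arbitrary values on any finite set of such classes, which gives (ii). Claim (iii) follows from the congruence $a^n\equiv\sum_{i<d}\binom{n}{i}(a-1)^i$ modulo $I^d$, valid for all $n\in\ZZ$.
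\end{proof}

\subsection{The case of free groups}

\begin{lemma}\label{free}
Equivalent elements of a free group of finite rank are conjugate.
\end{lemma}

\begin{proof}
Let $a\approx b$, let $(x_i)_i$ be a basis, and let $\rho$ be a finite-dimensional complex representation. The formula $\rho_z(x_i)=1+z(\rho(x_i)-1)$ defines a representation over $\CC[[z]]$ that is trivial modulo $z$. Composing a Taylor coefficient of $\tr\rho_z$ with any $\QQ$-linear map $\CC\to\QQ$, we get a polynomial class function. Thus $\tr\rho_z(a)=\tr\rho_z(b)$. Both sides are rational functions of $z$ without pole at $1$, so $\tr\rho(a)=\tr\rho(b)$. It follows that $a,b$ are conjugate in all finite quotients. Free groups are conjugacy separable, see \cite[Section I.4]{LS}.
\end{proof}

\section{Mapping classes of marked spheres}\label{spheres}

All homeomorphisms preserve orientation. We refer to \cite{FM} for the standard facts on mapping class groups used below.

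\subsection{The groups $\Gamma_n$}
Fix an ordered set $X\subset S^2$ of $n\geq 3$ marked points. Let $\Gamma_n$ be the group of isotopy classes of homeomorphisms of $S^2$ fixing $X$ pointwise. The group $\Gamma_3$ is trivial and $\Gamma_4$ is free of rank two. Any homeomorphism $f$ of $S^2$ with an ordered set $Y$ of $n$ fixed points determines a conjugacy class $[f,Y]$ in $\Gamma_n$. When we enlarge $Y$, the new points are placed at the end. For $\phi\in\Gamma_n$ and $L\subset X$ with $|L|\geq 3$, we denote by $\phi_L$ the mapping class obtained by forgetting $X\setminus L$.

Pick an $(n+1)$-st point $o$ and set $F=\pi_1(S^2\setminus X,o)$. We identify $\Gamma_{n+1}$ with a subgroup of $\Aut(F)$. The kernel of the forgetful map $\Gamma_{n+1}\to\Gamma_n$ is the group of inner automorphisms, which we identify with $F$. Thus $g\gamma g^{-1}=g(\gamma)$ for $g\in\Gamma_{n+1}$ and $\gamma\in F$.

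Suppose that $f$ fixes $X\cup x$, and let $\sigma$ be a path from $o$ to $x$ in $S^2\setminus X$. Then $[f,X\cup x]$ is represented by the automorphism
\begin{equation}\label{lift}
F\longrightarrow F,\quad \gamma\longmapsto \sigma\, f(\sigma^{-1}\gamma\sigma)\,\sigma^{-1}.
\end{equation}
If $f$ also fixes $o$ and induces $t\in\Gamma_{n+1}$, then \eqref{lift} is the product $\sigma f(\sigma)^{-1}\cdot t$.

\subsection{Linking numbers}
A \emph{divisor} is a finite integral combination of points of $S^2$ with sum of coefficients zero. A 1-cycle in $S^2$ has a winding number function on its complement. This function is defined up to an additive constant, so it can be evaluated on divisors.

Let $\xi,\zeta$ be divisors on $\Fix f$ with disjoint supports. Pick a 1-chain $\sigma$ with $\partial\sigma=\xi$ missing the support of $\zeta$, and let $\lk_f(\xi,\zeta)\in\ZZ$ be the value on $\zeta$ of the winding number function of $f\sigma-\sigma$. It does not depend on $\sigma$, because $f$ acts trivially on the homology of the complement of the support of $\zeta$. For $\xi,\zeta$ supported in $X$, we get in this way a homomorphism $\Gamma_n\to\ZZ$. So equivalent mapping classes have the same linking numbers.

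The pairing $\lk_f$ is bilinear and symmetric. To see the symmetry, isotope $f$ relative to the supports until it fixes one more point $\infty$, and join the identity to $f$ by an isotopy $(f_s)_s$ of $\CC=S^2\setminus\infty$. Then $\lk_f$ is the bilinear extension of the symmetric function assigning to $(a,b)$ the number of turns of the vector $f_s(a)-f_s(b)$.

Two distinct points $x,y$ of a finite set $Y\subset\Fix f$ are \emph{twins in $Y$} if $\lk_f(x-y,\zeta)=0$ for all divisors $\zeta$ on $Y\setminus\{x,y\}$. If there are no twins, we call $Y$ and $[f,Y]$ \emph{twin-free}. This property is invariant under $\approx$.

\subsection{Blocks}
A set $J\subset X$ with $2\leq|J|\leq n-2$ is a \emph{block} of $\phi\in\Gamma_n$ if $\phi$ preserves the isotopy class of a simple closed curve separating $J$ from $X\setminus J$. Blocks depend only on the conjugacy class of $\phi$. A divisor on a block and a divisor on its complement have linking number zero. In particular, a block with two elements is a pair of twins. By the Nielsen--Thurston classification, for $n\geq4$ the class $\phi$ is pseudo-Anosov if and only if it has no blocks.

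\begin{lemma}\label{reducible}
Let $n\geq5$ and let $\phi\approx\phi'$ be elements of $\Gamma_n$, both having blocks. If $\phi_L$ is conjugate to $\phi'_L$ for all $L\subsetneq X$ with $|L|\geq 3$, then $\phi$ is conjugate to $\phi'$.
\end{lemma}

\begin{proof}
Let $J,J'$ be blocks of $\phi,\phi'$. Replacing them by their complements if necessary, we can assume that $|J\cap J'|\geq2$ and $J\cup J'\neq X$. Indeed, either the two blocks can be made nested, or they divide $X$ into four non-empty parts, one of which has at least two elements.

We claim that $K=J\cap J'$ is a block of $\phi$. We may assume that $K\neq J$. Pick $p\notin J\cup J'$. Then $K$ is a block of $\phi'_{J\cup p}$, hence of $\phi_{J\cup p}$. The latter class is the restriction of $\phi$ to an invariant disk containing $J$, with the boundary collapsed to a point. This proves the claim. By symmetry, $K$ is a block of $\phi'$.

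All curves separating $K$ from $X\setminus K$ lie in one orbit of $\Gamma_n$. So we can assume that $\phi,\phi'$ preserve the same such curve $C$. Pick $q\in K$. The map $\psi\mapsto(\psi_{K\cup p},\psi_{(X\setminus K)\cup q})$ is a surjection of the stabilizer of $C$ onto the product of the two mapping class groups, with kernel generated by the Dehn twist $T_C$. Hence $\phi'$ is conjugate to $\phi T_C^k$ for some $k$. For marked points $q_1\in K\setminus q$ and $p_1\notin K\cup p$ we have $\lk_{T_C}(q-p,q_1-p_1)=\pm1$. Therefore $k=0$.
\end{proof}

\subsection{The operator $R$}
Let $\Sigma$ be the compact surface obtained from $S^2$ by replacing each marked point with a boundary circle. Represent $\phi\in\Gamma_n$ by a homeomorphism $f$ of $\Sigma$. Formula \eqref{lift} associates with any fixed point of $f$ a conjugacy class in $\Gamma_{n+1}$. This class depends only on the Nielsen class $c$ of the point and is denoted $\langle c\rangle$. Set
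$$R(\phi)=\sum_c\ind(f,c)\,\langle c\rangle.$$
This is the image of the Reidemeister trace of $f$. It therefore depends only on $\phi$, and it can be computed on a bouquet of circles. If $g\in\Gamma_{n+1}$ is a lift of $\phi$ and $\partial_i$ are the Fox derivatives in a basis $(x_i)_i$ of $F$, the computation gives
\begin{equation}\label{fox}
R(\phi)=g-\tr M(g),\qquad M(g)_{ij}=\overline{\partial_i(g(x_j))}\;g\ \in\ZZ[\Gamma_{n+1}],
\end{equation}
see \cite{FH,Ji}. Here the overbar inverts the elements of $F$, and in the first equality group elements stand for their conjugacy classes.

We extend $R$ linearly to formal sums of conjugacy classes, so that it can be iterated. The \emph{terms} of such a sum are the classes with non-zero coefficient.

\begin{lemma}\label{Rpoly}
Let $\phi\approx\phi'$ in $\Gamma_n$ and let $q\geq1$. Over each equivalence class of $\Gamma_{n+q}$, the coefficients of $R^q(\phi)$ and those of $R^q(\phi')$ have the same sum.
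\end{lemma}

\begin{proof}
The chain rule gives $M(gh)=M(g)M(h)$. Since $\Gamma_{n+1}$ acts trivially on $H_1(F)$, the matrix $M(g)$ is the identity modulo $I$. So the linear extension of $M$ carries $I^d$ to matrices over $I^d$. Let $\chi$ be a polynomial class function on $\Gamma_{n+1}$. Then $g\mapsto\chi(g-\tr M(g))$ is again a polynomial class function. By \eqref{fox} and the surjectivity of $\Gamma_{n+1}\to\Gamma_n$, the function $\chi\circ R$ is a polynomial class function on $\Gamma_n$. It remains to iterate and to apply Lemma \ref{basic}(ii).
\end{proof}

\begin{lemma}\label{Rterms}
{\rm (i)} If $J$ is a block of $\phi$, then each term of $R(\phi)$ has $J$ or $J\cup o$ as a block. If $|J|=2$, then each term has $J$ as a block.

{\rm (ii)} Let $f$ be a pseudo-Anosov homeomorphism of $(S^2,X)$. Modulo classes having a two-element block,
$$R^q[f,X]\equiv\sum\ind(f,y_1)\cdots\ind(f,y_q)\,[f,X\cup y_1\cup\cdots\cup y_q],$$
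where the sum runs over the sequences of distinct points $y_1,\dots,y_q\in\Fix f\setminus X$.
\end{lemma}

\begin{proof}
(i) Choose a representative on $\Sigma$ that preserves a curve $C$ surrounding $J$ and has no fixed points on $C\cup\partial\Sigma$. Every fixed point lies on one side of $C$, which gives the first claim. If $|J|=2$, choose instead a representative that is the identity on the pair of pants cut off by $C$ on the side of $J$, and has no fixed points on the rest of $\partial\Sigma$. A Nielsen class meeting these pants contains one of their interior points. Pushing $C$ across this point, we get an invariant curve surrounding $J$ alone.

(ii) The map $f$ acts on the circles of directions at the marked points, so it extends to $\Sigma$. The fixed points in the interior are isolated and give the displayed sum for $q=1$. For a fixed point on the circle over $p\in X$, the automorphism \eqref{lift} fixes a simple loop $\gamma\in F$ around $p$, that is, it commutes with $\gamma$. As an element of $\Gamma_{n+1}$, this loop is a Dehn twist, or its inverse, about a curve surrounding $\{p,o\}$. Hence $\{p,o\}$ is a block. The general case follows by induction, using (i) and the fact that $f$ remains pseudo-Anosov when more fixed points are marked.
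\end{proof}

\section{Periodic points of pseudo-Anosov maps}\label{dynamics}

In this section $f$ is a pseudo-Anosov homeomorphism of $(S^2,X)$ fixing $X$ pointwise, and $Z$ is the union of $X$ with the set of singularities of its foliations.

\subsection{Conventions}
We use the following facts, see \cite{FLP,FM}. The surface $S^2\setminus Z$ has flat charts in which $f$ is affine with linear part $\pm\operatorname{diag}(\lambda,\lambda^{-1})$, where $\lambda>1$. Thus unstable leaves are horizontal and stable leaves are vertical. The map $f$ is topologically mixing. Its periodic points are dense, and each set $\Fix f^m$ is finite. Each half-leaf issued from a periodic point is dense and contains no other periodic point. Every fixed point has a neighborhood containing no other full orbit.

A fixed point outside $Z$ has index $-1$ or $+1$ according as the sign above is $+$ or $-$. A fixed singularity with $p\geq3$ prongs has index $1-p$ or $1$. So all fixed points outside $X$ have non-zero index. A \emph{box} is an embedded closed rectangle in $S^2\setminus Z$ with horizontal and vertical sides.

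The next observation is familiar from the study of the Burau representation, cf.\ \cite{BB}.

\begin{lemma}\label{parity}
Suppose that $Z\subset\Fix f$. If $x,y\in\Fix f\setminus Z$ and $\lk_f(x-y,\zeta)=0$ for all divisors $\zeta$ on $Z$, then $x$ and $y$ have the same index.
\end{lemma}

\begin{proof}
Orient the horizontal foliation along a path $\sigma$ from $y$ to $x$ in $S^2\setminus Z$, and apply $f$. We see that the two indices agree if and only if the foliation is orientable along the loop $f\sigma-\sigma$. By assumption, this loop is null-homologous in $S^2\setminus Z$.
\end{proof}

\subsection{Homoclinic points}\label{homoclinic}
Suppose in this subsection that $Z=X$ and that $f$ fixes the base point $o\notin X$. Let $t\in\Gamma_{n+1}$ be the class of $f$, and let $U$ be a small box centered at $o$. A point $u\neq o$ is \emph{homoclinic} if it lies on both leaves through $o$ or, equivalently, if $f^su\in U$ for all large $|s|$. Let $w_u\in F$ be the loop going from $o$ to $u$ along the stable leaf and coming back along the unstable leaf. Clearly, $w_{fu}=tw_ut^{-1}$.

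Let $u_1,\dots,u_r$ be homoclinic points, where $r\geq1$. Consider a sequence of points $x_j\in\Fix f^{N_j}$ and integers
$$a_{1j}<\cdots<a_{rj}<a_{r+1,j}=a_{1j}+N_j.$$
We say that $(x_j)_j$ \emph{shadows $u_1,\dots,u_r$ at the times $a_{ij}$} if the following holds for all $i$: the \emph{gaps} $n_{ij}=a_{i+1,j}-a_{ij}$ tend to infinity with $j$; the points $f^{a_{ij}}x_j$ tend to $u_i$; and $f^sx_j\in U$ whenever $a_{ij}+L\leq s\leq a_{i+1,j}-L$, where $L$ does not depend on $j$.

\begin{lemma}\label{shadow}
{\rm (i)} The loops $w_u$ generate $F$.

{\rm (ii)} Given $u_1,\dots,u_r$ and times whose gaps tend to infinity, there is a sequence, defined for large $j$, that shadows these points at these times.

{\rm (iii)} For any sequence shadowing $u_1,\dots,u_r$ and all large $j$, the class $[f^{N_j},X\cup x_j]$ is represented by $t^{n_{rj}}w_{u_r}\cdots t^{n_{1j}}w_{u_1}$.

{\rm (iv)} Given $u_1,u_2,u_3$, for all large $m$ there is a homoclinic point $u$ such that $w_u=t^{-2m}w_{u_3}t^mw_{u_2}t^mw_{u_1}$.
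\end{lemma}

\begin{proof}
(i) Take a stable and an unstable segment issued from $o$. If they are long enough, then by density their union contains a small polygon around each marked point. The fundamental group of this connected graph then maps onto $F$, and it is generated by loops $w_u$.

(ii) The point $o$ and the orbits of the $u_i$ form a compact hyperbolic set in $S^2\setminus Z$. Follow the orbit of $u_i$ until the middle of the $i$-th gap, and jump to the orbit of $u_{i+1}$, where $u_{r+1}=u_1$. These periodic pseudo-orbits have jumps tending to zero. Apply the Anosov closing lemma \cite[Theorem 6.4.15]{KH}.

(iii) Increase $L$ so that $f^su_i$ is interior to $U$ for $|s|\geq L$. Whenever $f^sx_j\in U$, let $\sigma_s$ be the straight segment from $o$ to $f^sx_j$. For two such times $s\leq s'$, set
$$g(s',s)=\sigma_{s'}\,f^{s'-s}(\sigma_s)^{-1}\cdot t^{s'-s}\in\Gamma_{n+1}.$$
Then $g(s'',s')g(s',s)=g(s'',s)$. By \eqref{lift}, the element $g(s+N_j,s)$ represents $[f^{N_j},X\cup f^sx_j]=[f^{N_j},X\cup x_j]$. If the orbit stays in $U$ from time $s$ to time $s'$, then $g(s',s)=t^{s'-s}$ because $f$ is linear there. For $s=a_{ij}-L$ and $s'=a_{ij}+L$, the segment $\sigma_s$ converges to the unstable segment ending at $f^{-L}u_i$, and $\sigma_{s'}$ converges to the stable segment ending at $f^Lu_i$. So for large $j$,
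$$g(s',s)=w_{f^Lu_i}\,t^{2L}=t^Lw_{u_i}t^L.$$
Multiplying over one period, we obtain the claim.

(iv) Consider the bi-infinite pseudo-orbit with two jumps that passes through $u_1,u_2,u_3$ at the times $0,m,2m$. By the shadowing lemma \cite[Theorem 18.1.2]{KH}, it is closely followed by the orbit of a point $u$, which is then homoclinic. For this orbit, the computation in (iii) gives $g(2m+L,-L)=t^Lw_{u_3}t^mw_{u_2}t^mw_{u_1}t^L$. By the definition of $w_u$, the same element is equal to $t^{2m+L}w_ut^L$.
\end{proof}

\subsection{Homology of periodic orbits}
We return to an arbitrary $f$.

\begin{lemma}\label{generic}
Let $W\supset Z$ be a finite set of periodic points.

{\rm (i)} Every class in $H_1(S^2\setminus W)$ is represented by $f^k\sigma-\sigma$, for some $k\geq1$ with $W\subset\Fix f^k$ and some 1-chain $\sigma$ in $S^2\setminus W$ whose boundary is a divisor on $\Fix f^k$.

{\rm (ii)} There are $c\notin W$ and $k\geq1$ such that $W\cup c\subset\Fix f^k$ and $\lk_{f^k}(c-p,x-y)\neq0$ for all distinct $p,x,y\in W$.
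\end{lemma}

\begin{proof}
Replace $f$ by a power fixing $W$ and one more point $o$, and apply Lemma \ref{shadow} with $W$ as the marked set. The classes $v_u=-[w_u]$ generate $H_1(S^2\setminus W)$, on which $f$ acts trivially. Let $v$ be any non-empty sum of these classes. By Lemma \ref{shadow}(ii) and the computation of $g(s+N_j,s)$ above, for all large $k$ there are a point $c\in\Fix f^k\setminus W$ and a path $\sigma$ from $o$ to $c$ with $[f^k\sigma-\sigma]=v$. Taking differences, we obtain (i).

For (ii), choose $v$ with pairwise distinct winding numbers at the points of $W$. This is possible because such sums do not lie in a finite union of hyperplanes. Then
$$\lk_{f^k}(c-p,x-y)=\lk_{f^k}(c-o,x-y)+k\lk_f(o-p,x-y).$$
The first summand is non-zero and independent of $k$. So the sum is non-zero for large $k$.
\end{proof}

\subsection{Counting visits}\label{visits}
The periodic points, together with the intersection points of their stable and unstable leaves, form a countable invariant set. A polygonal 1-chain is \emph{admissible} if it meets this set only in the support of its boundary. Every divisor on $S^2\setminus Z$ bounds an admissible chain.

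Let $\zeta$ be a divisor on the periodic points outside $Z$, with $f^k\zeta=\zeta$. Choose an admissible $\sigma$ with $\partial\sigma=\zeta$, and let $\omega$ be a winding number function of the cycle $f^k\sigma-\sigma$. This function is bounded, and it is locally constant off the cycle. Let $N$ be a multiple of $k$ such that $f^N$ fixes the support of $\zeta$ pointwise. If $x,y\in\Fix f^N$ have orbits missing this support, then for all $s\in\ZZ$,
\begin{equation}\label{birkhoff}
\lk_{f^N}(f^{-s}\zeta,x-y)=\sum_{i\in\ZZ/N,\ i\equiv s\ (\mathrm{mod}\ k)}\big(\omega(f^ix)-\omega(f^iy)\big).
\end{equation}
Indeed, $f^N(f^{-s}\sigma)-f^{-s}\sigma$ is the sum of the cycles $f^{lk-s}(f^k\sigma-\sigma)$ for $0\leq l<N/k$.

\begin{lemma}\label{kite}
Let $Q$ be a box. For all large $k$, there are $\zeta$ and $\sigma$ as above such that $\zeta$ is supported in $Q$ and $f^k\sigma-\sigma$ bounds a disk $D\subset Q$ containing the center of $Q$ in its interior. One can take for $\omega$ the characteristic function of $D$.
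\end{lemma}

\begin{proof}
Fix a small open set near the lower left corner of $Q$, with closure in the interior of $Q$. By mixing, for all large $k$ it contains both $x$ and $f^kx$ for some $x$. The vertical segment of $Q$ through $x$ is carried by $f^k$ to a very short segment in $Q$. The horizontal segments of $Q$ through the latter pull back to very short segments in $Q$. Hence $f^k$ restricts to an affine map $A$ from a thin strip of full height near the left side of $Q$ onto a thin strip of full width near the bottom. In the same way, $f^k$ restricts to an affine map $B$ from a strip of full height near the right side onto a strip of full width near the top.

The maps $A$, $B$ and $BA$ have fixed points $a$, $b$ and $p$, respectively. Set $q=Ap$, so that $Bq=p$. The points $a,q,b,p$ are near the lower left, lower right, upper right and upper left corners. The segment $[a,p]$ lies in the domain of $A$, and $[b,q]$ lies in that of $B$. For $\sigma=[a,p]+[b,q]$ we therefore have
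$$f^k\sigma-\sigma=[a,q]+[q,b]+[b,p]+[p,a].$$
Bending the two segments of $\sigma$ slightly within their strips, we make $\sigma$ admissible and keep this polygon simple. Set $\zeta=\partial\sigma$, after changing the sign of $\sigma$ if necessary.
\end{proof}

\begin{lemma}\label{expose}
Let $o$ be any fixed point of $f$, possibly in $Z$, and let $U$ be a neighborhood of $o$. There are $k\geq1$, an $f$-invariant set $W\subset\Fix f^k\setminus(Z\cup o)$, and a divisor $\zeta$ on $W$ such that
$$\#\{i\in\ZZ/N: f^ix\notin U\}\leq\lk_{f^N}(\zeta,x-o)$$
for all positive multiples $N$ of $k$ and all $x\in\Fix f^N\setminus W$.
\end{lemma}

\begin{proof}
Call a function $\omega$ \emph{realizable} if there are $k,W,\zeta$ of the indicated kind with $\sum_{i\in\ZZ/N}\omega(f^ix)=\lk_{f^N}(\zeta,x-o)$ for all such $N,x$. Sums of realizable functions are realizable. Summing \eqref{birkhoff} over $s$ modulo $k$, we see that the winding number functions considered there are realizable, provided that the divisor misses $o$ and $\omega(o)=0$.

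By Lemma \ref{generic}(i), there is a bounded realizable function $\omega_0$ equal to $0$ on an open neighborhood $U_0\subset U$ of $o$ and to $1$ on an open neighborhood $V$ of $Z\setminus o$. Cover the compact set $S^2\setminus(U_0\cup V)$ by the interiors of finitely many disks from Lemma \ref{kite}, using boxes that miss $o$. Add to $\omega_0$ a large multiple of the sum of their characteristic functions. The result is realizable, non-negative, and at least $1$ outside $U_0$.
\end{proof}

\section{Transfer of periodic points}\label{transfer}

We show here that an equivalence between mapping classes extends to their periodic points.

\subsection{Finite sets of periodic points}

\begin{lemma}\label{many}
Let $f$ be a pseudo-Anosov homeomorphism of $(S^2,X)$ fixing $X$ pointwise, and let $\phi'\approx[f,X]$. Then $\phi'$ is represented by a pseudo-Anosov homeomorphism $f'$ of $(S^2,X)$. For any finite set $W_0$ of periodic points of $f$, there are $m\geq1$ and ordered sets $Y,Y'$ extending $X$ such that $W_0\subset Y$ and
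$$[f^m,Y]\approx[f'^m,Y'].$$
\end{lemma}

\begin{proof}
Define $Z\supset X$ as in Section \ref{dynamics}. By Lemma \ref{basic}(i), we may pass to powers and assume that $Z\subset\Fix f$. For each $z\in Z$, apply Lemma \ref{expose} to a neighborhood of $z$ containing no other full orbit. We get a finite set $W_z\not\ni z$ of periodic points and a divisor $\zeta_z$ on $W_z$ such that, for all sufficiently divisible $m$,
\begin{equation}\label{witness}
\lk_{f^m}(\zeta_z,x-z)>0\quad\text{for all }x\in\Fix f^m\setminus(W_z\cup z).
\end{equation}
Let $W_1$ be the union of $W_0$, $Z$ and all the $W_z$. Lemma \ref{generic}(ii) gives a periodic point $c\notin W_1$ such that, for all sufficiently divisible $m$,
\begin{equation}\label{nonzero}
\lk_{f^m}(c-p,x-y)\neq0\quad\text{for all distinct }p,x,y\in W_1.
\end{equation}
Fix $m$ for which $W=W_1\cup c$ lies in $\Fix f^m$ and both conditions hold. Twins and indices refer from now on to $f^m$. By \eqref{nonzero}, the set $W$ is twin-free.

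Starting from $E=\Fix f^m$, we delete points one at a time, always keeping $W\subset E$. Suppose that $x,y$ are twins in the current set $E$. They do not both lie in $W$, so we may assume that $x\notin W$. By \eqref{witness}, $y\notin Z$. By Lemma \ref{parity}, $x$ and $y$ have the same index. We delete $x$. The process ends with a twin-free set $Y\supset W$, which we order so that it extends $X$. Set $q=|Y\setminus X|$.

Consider one step of the process and a twin-free set $T$ with $X\subset T\subset E$. If $x\in T$, then $y\notin T$, and replacing $x$ by $y$ changes neither the linking numbers of $T$ nor the indices of its points. By successive replacements, any twin-free set $T$ with $X\subset T\subset\Fix f^m$ is thus turned into a subset of $Y$ of the same cardinality. If $|T|=|Y|$, then this subset is $Y$, and
$$\prod_{x\in T\setminus X}\ind(f^m,x)=\prod_{y\in Y\setminus X}\ind(f^m,y)\neq0.$$
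By Lemma \ref{Rterms}(ii), all twin-free contributions to $R^q[f^m,X]$ therefore have one and the same non-zero coefficient. In particular, the coefficients over the equivalence class of $[f^m,Y]$ have a non-zero sum. By Lemma \ref{Rpoly}, some term $\psi$ of $R^q(\phi'^m)$ is equivalent to $[f^m,Y]$.

Suppose that $\phi'$ has a block. By Lemma \ref{Rterms}(i), $\psi$ has a block such that both it and its complement contain at least two points of $X$. Label the marked points of $\psi$ by $Y$. Choose $p\in X$ on the same side as $c$, and distinct $x,y\in X$ on the other side. The linking number of $c-p$ and $x-y$ vanishes for $\psi$, hence for $[f^m,Y]$. This contradicts \eqref{nonzero}. So $\phi'$ has a pseudo-Anosov representative $f'$. Since $\psi$ is twin-free, Lemma \ref{Rterms}(ii) shows that $\psi=[f'^m,Y']$ for some $Y'$.
\end{proof}

\subsection{One more fixed point}
Once the singularities are marked, we can transfer a fixed point without passing to a power.

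\begin{lemma}\label{one}
Let $f,f'$ be pseudo-Anosov homeomorphisms of $(S^2,Y)$, $(S^2,Y')$ with $[f,Y]\approx[f',Y']$. Suppose that $Y$ contains the singularities of $f$. Then for each $x\in\Fix f\setminus Y$ there is $x'\in\Fix f'\setminus Y'$ such that $[f,Y\cup x]\approx[f',Y'\cup x']$.
\end{lemma}

\begin{proof}
By Lemma \ref{many}, no class with a block is equivalent to $[f,Y\cup x]$. If $[f,Y\cup y]\approx[f,Y\cup x]$, then $\lk_f(x-p,c-d)=\lk_f(y-p,c-d)$ for all distinct $p,c,d\in Y$. By Lemma \ref{parity}, $x$ and $y$ have the same index. So the coefficients of $R[f,Y]$ over the equivalence class of $[f,Y\cup x]$ have a non-zero sum. Apply Lemma \ref{Rpoly}, and then Lemma \ref{Rterms}(ii) to $f'$.
\end{proof}

\subsection{The class of the identity}

\begin{lemma}\label{identity}
Let $a,b\in\Gamma_n$. If $a\approx1$, then $a=1$. If $a^m=b^m$ for some $m\geq1$, then $a=b$.
\end{lemma}

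\begin{proof}
For $n\leq4$, the first claim follows from Lemma \ref{free}. For $n\geq5$, the class $a$ has a block by Lemma \ref{many}, and we conclude by induction and Lemma \ref{reducible}. If $a^m=b^m$ and $\chi$ is a polynomial function, then $k\mapsto\chi(a^kb^{-k})$ is a polynomial that is constant on $m\ZZ$. Hence $ab^{-1}\approx1$.
\end{proof}

\section{The conjugacy theorem}\label{conjugacy}

\subsection{The statement}

\begin{theor}\label{main}
For all $n\geq3$, two elements of $\Gamma_n$ on which all polynomial class functions agree are conjugate in $\Gamma_n$.
\end{theor}

For $n\leq4$, this is Lemma \ref{free}. If both elements have blocks, we use induction on $n$ and Lemma \ref{reducible}. Otherwise both are pseudo-Anosov, by Lemma \ref{many}. The rest of the section treats this case and does not use the induction hypothesis.

\subsection{Matching the periodic points}
Let $[f,X]\approx[f',X']$ with $f,f'$ pseudo-Anosov. Roots are unique by Lemma \ref{identity}, so it is enough to prove that $[f^m,X]=[f'^m,X']$ for some $m\geq1$. It is also enough to prove this after adding marked points. Applying Lemma \ref{many} twice, we can thus assume that $X$ and $X'$ contain the singularities of $f$ and $f'$, respectively.

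After passing to a further power, Lemma \ref{generic}(ii) gives a point $o\in\Fix f\setminus X$ with $\lk_f(o-p_1,p_2-p_3)\neq0$, where $p_1,p_2,p_3$ are the first three marked points. Lemma \ref{one} gives a corresponding point $o'$ for $f'$. Conjugating $f'$, we assume that $X'=X$ and $o'=o$. We keep the notation $n=|X|$. The maps $f,f'$ now represent equivalent elements $t,t'\in\Gamma_{n+1}$, and we shall prove that these are conjugate.

Apply Lemma \ref{many} repeatedly, alternating the roles of $f$ and $f'$. We obtain integers $m_j\geq1$ divisible by $j!$ and increasing sequences of finite ordered sets $Y_j,Y'_j$ extending $X\cup o$ such that
\begin{equation}\label{chain}
[f^{m_j},Y_j]\approx[f'^{m_j},Y'_j]
\end{equation}
and such that the $Y_j$ and the $Y'_j$ exhaust the periodic points of $f$ and $f'$. The orderings define a bijection $h$ from the periodic points of $f$ to those of $f'$, equal to the identity on $X\cup o$.

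A \emph{test sequence} for $f$ is a sequence $(x_j,N_j)$, defined for infinitely many $j$, where $N_j$ is a positive multiple of $m_j$ and $x_j\in\Fix f^{N_j}\setminus Y_j$. By \eqref{chain} and Lemma \ref{one}, it has a \emph{partner}, that is, a test sequence $(x'_j,N_j)$ for $f'$ with
\begin{equation}\label{partner}
[f^{N_j},Y_j\cup x_j]\approx[f'^{N_j},Y'_j\cup x'_j].
\end{equation}
Likewise, every test sequence for $f'$ has a partner.

\subsection{Excursions}\label{excursions}
Let $\widehat\ZZ$ be the profinite completion of $\ZZ$. An \emph{excursion} of $f$ is a pair $(u,a)$, where $u$ is a homoclinic point and $a\in\widehat\ZZ$, considered up to the relation $(u,a)=(fu,a+1)$. The second entry is needed because $h$ is not known to commute with the dynamics.

A test sequence has \emph{type} $(e_1,\dots,e_r)$, where $e_i=(u_i,a_i)$, if it shadows $u_1,\dots,u_r$ at times $a_{ij}$ that tend to $a_i$ in $\widehat\ZZ$. Lemma \ref{shadow}(ii) provides such a sequence for any times $a_{ij}\to a_i$ whose gaps are at least $2m_j$ and have sum divisible by $m_j$. Indeed, for large $j$ the orbit of $x_j\neq o$ spends $m_j$ consecutive times in $U$, so that $x_j\notin Y_j$. In particular, every single excursion is the type of a test sequence.

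\begin{lemma}\label{matching}
There is a map $e\mapsto e'$ from the excursions of $f$ to those of $f'$ with the following property. If a test sequence has type $(e_1,\dots,e_r)$, then any partner has a subsequence whose type is a permutation of $(e'_1,\dots,e'_r)$.
\end{lemma}

\begin{proof}
{\it Step 1.} Let $\mathcal D$ be the group of divisors on the periodic points of $f$ outside $X\cup o$. For $\zeta\in\mathcal D$, choose $k$ and $\omega$ as in Section \ref{visits}, with $\omega(o)=0$. The function $\omega$ vanishes near $o$ and is constant near each homoclinic point. Apply \eqref{birkhoff} to a test sequence of type $(e_1,\dots,e_r)$, with $y=o$. Since $f$ is linear on $U$, only the times at bounded distance from the $a_{ij}$ contribute. So for large $j$,
\begin{equation}\label{additive}
\lk_{f^{N_j}}(\zeta,x_j-o)=\sum_{i=1}^r\Lambda_{e_i}(\zeta),\qquad
\Lambda_{(u,a)}(\zeta)=\sum_{d\equiv-a\ (\mathrm{mod}\ k)}\omega(f^du).
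\end{equation}
The case $r=1$ shows that $\Lambda_e:\mathcal D\to\ZZ$ does not depend on the choices.

{\it Step 2.} The functions $\Lambda_e$ are linearly independent. Indeed, let $e_i=(u_i,a_i)$ be finitely many distinct excursions. Choose representatives so that $u_i=u_1$ whenever these points lie in the same orbit. For such $i\neq1$ we have $a_i\neq a_1$. Take a box centered at $u_1$ that misses $o$ and all other points of the orbits of the $u_i$. Apply Lemma \ref{kite} with $k$ so divisible that $a_i\not\equiv a_1$ modulo $k$ for these $i$. If $s\equiv a_1$ modulo $k$, then $\Lambda_{e_i}(f^{-s}\zeta)$ is the number of $d\equiv s-a_i$ with $f^du_i\in D$. This is $1$ for $i=1$ and $0$ otherwise. Steps 1 and 2 apply to $f'$ as well.

{\it Step 3.} Let $(x'_j,N_j)$ be a partner of a test sequence of type $(e_1,\dots,e_r)$. By \eqref{partner} and \eqref{additive}, for each $\zeta\in\mathcal D$ and all large $j$,
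\begin{equation}\label{same}
\lk_{f'^{N_j}}(h\zeta,x'_j-o)=\sum_i\Lambda_{e_i}(\zeta).
\end{equation}
Let $U'$ be a small box for $f'$ centered at $o$, and apply Lemma \ref{expose} to $f',o,U'$. The finite set in that lemma lies in $Y'_j$ for large $j$, so it does not contain $x'_j$. By \eqref{same}, the number of times $s\in\ZZ/N_j$ with $f'^sx'_j\notin U'$ is bounded. It is positive because $x'_j\neq o$.

Pass to a subsequence on which this number is constant, and on which each cyclic gap between consecutive such times is constant or tends to infinity. At least one gap tends to infinity, since $N_j$ does. The times then fall into clusters of bounded length. Pick the first time $a$ of each cluster. By compactness, we can assume that $a$ converges in $\widehat\ZZ$ and that $f'^ax'_j$ converges in $S^2$. The limit point is not $o$, and its iterates of large positive or negative order lie in $U'$. So it is homoclinic. Our subsequence therefore has some type $(\varepsilon_1,\dots,\varepsilon_q)$ with $q\geq1$, and \eqref{same} gives
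\begin{equation}\label{sums}
\sum_{i=1}^r\Lambda_{e_i}=\sum_{l=1}^q\Lambda_{\varepsilon_l}\circ h.
\end{equation}

{\it Step 4.} Take $r=1$ in \eqref{sums}. By symmetry, each $\Lambda_{\varepsilon_l}\circ h$ is itself a non-empty sum of functions $\Lambda_e$. Step 2 then forces $q=1$. Thus for every $e$ there is a unique $e'$ with $\Lambda_e=\Lambda_{e'}\circ h$. For arbitrary $r$, Formula \eqref{sums} and Step 2 show that the $\varepsilon_l$ are the $e'_i$ in some order.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Lemma \ref{matching} gives neither the order of the excursions nor the gaps between them. We read both in a free quotient. Let $\theta:\Gamma_{n+1}\to\Gamma_4$ forget all points except $p_1,p_2,p_3,o$. Note that $\theta(F)=\Gamma_4$. By the choice of $o$, the element $\tau=\theta(t)$ is non-trivial. Let $H$ be its centralizer in $\Gamma_4$, a cyclic group. By Lemma \ref{free}, after conjugating $f'$ we have $\theta(t')=\tau$.

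{\it Step 1.} The group $G=\langle F,t\rangle$ is generated by $t$ and by finitely many loops $v_k=w_{u_k}$ such that the elements $b_k=\theta(v_k)$ lie outside $H$ and in pairwise distinct double cosets of $H$. To see this, use Lemma \ref{shadow}(i) to choose a finite generating set $w_1,\dots,w_q$ of $F$ consisting of loops of the form $w_u$. One of them, say $v_0$, has image outside $H$. For $1\leq k\leq q$, set
$$v_k=t^{-2d_k}v_0t^{d_k}w_kt^{d_k}v_0.$$
By Lemmas \ref{shadow}(iv) and \ref{words}(iii), suitable large $d_1,\dots,d_q$ have the required properties.

{\it Step 2.} Let $e_k=(u_k,0)$. Choose a homoclinic point of $f'$ representing $e'_k$, and let $v'_k\in F$ be its loop. Another choice conjugates $v'_k$ by a power of $t'$. Set $b'_k=\theta(v'_k)$.

Take any indices $k_1,\dots,k_r$, and any gaps $n_{1j},\dots,n_{rj}$ that are positive multiples of $2m_j$. With $a_{1j}=0$, they determine a test sequence of type $(e_{k_1},\dots,e_{k_r})$. Apply Lemma \ref{matching}, forget $Y_j\setminus X$ in \eqref{partner}, and use Lemma \ref{shadow}(iii) on both sides. Along a subsequence we obtain
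\begin{equation}\label{twowords}
t^{n_{rj}}v_{k_r}\cdots t^{n_{1j}}v_{k_1}\approx t'^{\,n'_{rj}}v'_{l_r}\cdots t'^{\,n'_{1j}}v'_{l_1},
\end{equation}
where $(l_i)_i$ is a permutation of $(k_i)_i$, all $n'_{ij}$ tend to infinity, and $\sum_in'_{ij}=\sum_in_{ij}$. By Lemma \ref{free}, the images of the two sides under $\theta$ are conjugate.

For $r=1$, Lemma \ref{words}(i) shows that $b'_k\notin H$. Lemma \ref{words}(ii) then gives $b'_k=c_k^{-1}b_kc_k$ with $c_k\in H$. For $r=2$ and two distinct indices $k,l$, Lemma \ref{words}(ii) gives an equality
$$\tau^{d'}c_k^{-1}b_kc_k=\tilde c_l^{\,-1}\tau^{d}b_k\tilde c_k\qquad(d,d'\in\ZZ,\ \ \tilde c_k,\tilde c_l\in H)$$
and a similar one with $k,l$ exchanged. By \eqref{malnormal}, we have $\tilde c_k=c_k$, $\tilde c_l=c_l$, and $c_kc_l^{-1}\in\langle\tau\rangle$. Changing the choice of the $v'_k$, we make all $c_k$ equal. Conjugating $f'$ by a lift of their common value, we arrange that $b'_k=b_k$ for all $k$, while still $\theta(t')=\tau$.

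Now let $r$ be arbitrary. The double cosets of the $b_k$ are distinct, so Lemma \ref{words}(ii) and \eqref{malnormal} show that, after a cyclic permutation of the right-hand side of \eqref{twowords}, we have $l_i=k_i$ and $n'_{ij}=n_{ij}$ for all $i$ and large $j$.

{\it Step 3.} Let $\chi$ be a polynomial class function on $\Gamma_{n+1}$. By Lemma \ref{basic}(iii),
$$\chi(t^{n_r}v_{k_r}\cdots t^{n_1}v_{k_1})-\chi(t'^{\,n_r}v'_{k_r}\cdots t'^{\,n_1}v'_{k_1})$$
is a polynomial in $n_1,\dots,n_r$. If it were non-zero, we could choose the gaps in Step 2 outside its zero set for every $j$, contrary to what we have just proved. So it vanishes on all of $\ZZ^r$. Allowing some $n_i$ to be zero, we obtain
$$t^{n_r}v_{k_r}^{d_r}\cdots t^{n_1}v_{k_1}^{d_1}\approx t'^{\,n_r}v'^{\,d_r}_{k_r}\cdots t'^{\,n_1}v'^{\,d_1}_{k_1}$$
for all $n_i\in\ZZ$ and $d_i\geq1$. By Lemma \ref{basic}(iii) again, this holds for all $d_i\in\ZZ$.

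Thus every word in $t$ and the $v_k$ is equivalent to the same word in $t'$ and the $v'_k$. By Lemma \ref{identity}, if the first is trivial, then so is the second. We get a homomorphism $\Psi:G\to\Gamma_{n+1}$ with $\Psi(t)=t'$, $\Psi(v_k)=v'_k$, and $\Psi(g)\approx g$ for all $g\in G$.

{\it Step 4.} Since $G/F$ is infinite cyclic and generated by $t$, the group $F$ is the normal closure of the $v_k$ in $G$. So $\Psi$ restricts to an endomorphism $\psi$ of $F$, and $\psi\circ t=t'\circ\psi$. The homomorphisms $\lk(o-p,x-y)$ with distinct $p,x,y\in X$ restrict on $F$ to winding numbers, which separate the elements of $H_1(F)$. Hence $\psi$ induces the identity on $H_1(F)$.

Let $x_1,\dots,x_n\in F$ be standard loops around the marked points, with $x_1\cdots x_n=1$. The conjugacy class of $x_i$ in $F$ is fixed by $t$, so that of $\psi(x_i)$ is fixed by $t'$. A pseudo-Anosov map fixes no non-trivial conjugacy classes except the peripheral ones. Therefore $\psi(x_i)$ is conjugate to a power of some $x_j$, and homology shows that it is conjugate to $x_i$.

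After composition with an inner automorphism, $\psi$ fixes $x_1\cdots x_{n-1}$ and carries each element of the basis $x_1,\dots,x_{n-1}$ to a conjugate. By Artin's theorem \cite[Theorem 1.9]{Bi}, such an endomorphism is the automorphism induced by a pure braid. So $\psi\in\Gamma_{n+1}$ and $\psi t\psi^{-1}=t'$. \qed

\section{Braids and generalized Dehn twists}\label{applications}

\subsection{Vassiliev invariants}
Let $J$ be the two-sided ideal of $\QQ[B_n]$ generated by the differences between the standard generators and their inverses. A function $B_n\to\QQ$ is a \emph{Vassiliev invariant} if it vanishes on a power of $J$. The ideal $J$ is generated by the augmentation ideal of $\QQ[P_n]$. So $V$ is a Vassiliev invariant if and only if $p\mapsto V(pg)$ is a polynomial function on $P_n$ for every $g\in B_n$.

\begin{theor}\label{braids}
{\rm (i)} Two elements of $P_n$ on which all polynomial class functions agree are conjugate in $P_n$. This holds in particular if they are conjugate in the Malcev completion of $P_n$.

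{\rm (ii)} Two elements of $B_n$ on which all conjugation-invariant Vassiliev invariants agree are conjugate in $B_n$.
\end{theor}

\begin{proof}
We may assume that $n\geq2$.

(i) The group $\Gamma_{n+1}$ is the quotient of $P_n$ by the central subgroup generated by the full twist. By Theorem \ref{main}, equivalent pure braids are conjugate up to a power of the full twist. This power is trivial because they have the same exponent sum. A polynomial class function extends to a trace on the completed group algebra, which contains the Malcev completion. This gives the second claim.

(ii) Let $\beta,\beta'$ be the two braids, let $N=n!$, and let $\chi$ be a polynomial class function on $P_n$. Set
$$V(g)=\sum_b\chi(bg^Nb^{-1}),$$
where $b$ runs over representatives of $B_n/P_n$. This is a class function on $B_n$. It is a Vassiliev invariant by \eqref{product} and the identity $(pg)^N=p\,(gpg^{-1})\cdots(g^{N-1}pg^{1-N})\,g^N$. Hence $V(\beta)=V(\beta')$ for all $\chi$. By Lemma \ref{basic}(ii), $\beta'^N\approx b\beta^Nb^{-1}$ in $P_n$ for some $b$. By (i), $\beta^N$ and $\beta'^N$ are conjugate in $B_n$. A theorem of J.~Gonz\'alez-Meneses \cite{GM} says that two braids with the same $N$-th power are conjugate. So $\beta$ is conjugate to $\beta'$.
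\end{proof}

\subsection{Finite quotients}

\begin{theor}\label{finite}
Let $p$ be a prime. Two non-conjugate elements of $P_n$ remain non-conjugate in a quotient of $P_n$ that is a finite $p$-group. Two non-conjugate elements of $B_n$ remain non-conjugate in a finite quotient of $B_n$ in which the image of $P_n$ is a $p$-group.
\end{theor}

\begin{proof}
Let $\Gamma$ be $P_n$ or $B_n$, and let $J_\ZZ\subset\ZZ[\Gamma]$ be the ideal generated by the elements $g-1$ with $g\in P_n$. By Theorem \ref{braids}, the two elements are separated by a class function $\chi$ vanishing on some $J_\ZZ^d$. The ring $\ZZ[\Gamma]/J_\ZZ^d$ is finitely generated as an abelian group, so we may assume that $\chi$ takes integer values. For large $k$, it still separates the two elements modulo $p^k$. They are then non-conjugate in the image of $\Gamma$ in the units of the finite ring $(\ZZ/p^k)[\Gamma]/J_\ZZ^d$. The image of $P_n$ lies in the $p$-group $1+J_\ZZ$.
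\end{proof}

\subsection{Fractional twists}
Let $\Sigma$ now be a disk with $n$ holes and a base point $*$ on the outer boundary. Set $\pi=\pi_1(\Sigma,*)$ and $A=\QQ[\pi]$, with augmentation ideal $I$. The mapping class group of $(\Sigma,*)$ in the sense of \cite{MT} is $B_n$, and it acts on all the algebras $A/I^m$. For a simple closed curve $C$, the twists $(t_{k,C})_{k\in\QQ}$ of \cite{MT} form a unipotent one-parameter group of automorphisms of $A/I^m$, and $t_{1/2,C}$ is induced by the Dehn twist $T_C\in P_n$.

\begin{theor}\label{twists}
Let $\beta,\beta'\in B_n$. Suppose that for every $m$, their actions on $A/I^m$ are conjugate by a product of twists $t_{k,C}$, with $k\in\QQ$ and $C$ simple. Then $\beta$ and $\beta'$ are conjugate in $B_n$.
\end{theor}

\begin{proof}
Let $m\geq2$. It is known that a pure braid acts trivially on $A/I^m$, or equivalently on $\pi$ modulo the $m$-th term of its lower central series, if and only if it lies in the $(m-1)$-st term of the lower central series of $P_n$, see \cite{Da}. Let $Q_m$ be the Malcev completion of the quotient of $P_n$ by this term. The unipotent action of $P_n$ on $A/I^m$ extends to $Q_m$. The extended action is faithful, because $Q_m$ is torsion-free and each of its elements has a positive power coming from $P_n$. By the uniqueness of unipotent roots, $t_{k,C}$ is the action of $T_C^{2k}\in Q_m$.

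It follows that $\beta^{n!}$ and $\beta'^{\,n!}$ are conjugate in $Q_m$ for all $m$. Any polynomial class function on $P_n$ comes from a class function on some $Q_m$. So these two pure braids are equivalent, and we conclude by Theorem \ref{braids}(i) and \cite{GM}.
\end{proof}

\subsection{Remarks}
1. The invariants in Theorem \ref{braids} are invariants of closed braids. We do not claim that they extend to Vassiliev invariants of all links in the solid torus, and the theorem does not decide Vassiliev's conjecture for knots in $S^3$.

2. We leave open whether Theorem \ref{twists} holds for conjugation by arbitrary elements of the extended mapping class group of \cite{MT}, such as twists along non-simple curves. We also leave open its analogue for the Torelli groups of surfaces of positive genus. Our proof uses the planarity of the surface in Lemma \ref{parity} and in the construction of the free quotient $\theta$, among other places.

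\appendix
\numberwithin{equation}{section}

\section{Long words in free groups}

Let $\Phi$ be a free group of finite rank, let $\tau\in\Phi\setminus\{1\}$, and let $H$ be the centralizer of $\tau$. The group $H$ is cyclic and malnormal. Consequently,
\begin{equation}\label{malnormal}
cb\tilde c=b,\quad c,\tilde c\in H,\quad b\notin H\quad\Longrightarrow\quad c=\tilde c=1.
\end{equation}

\begin{lemma}\label{words}
For any finite set $B\subset\Phi\setminus H$ there is an integer $n_0$ with the following properties. Let $g=\tau^{n_1}b_1\cdots\tau^{n_r}b_r$ with $r\geq1$, $b_i\in B$ and $n_i\geq n_0$.

{\rm (i)} The element $g$ is not conjugate to an element of $H$.

{\rm (ii)} Suppose that $g$ is conjugate to $g'=\tau^{n'_1}b'_1\cdots\tau^{n'_r}b'_r$ with $b'_i\in B$ and $n'_i\geq n_0$. After a cyclic renumbering of the factors of $g'$, there are $c_i\in H$, indexed by $\ZZ/r$, such that $\tau^{n'_i}b'_i=c_{i-1}^{-1}\tau^{n_i}b_ic_i$ for all $i$.

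{\rm (iii)} Moreover, for any $b\in\Phi\setminus H$ and $a\in\Phi$, each double coset of $H$ contains $b\tau^da\tau^db$ for only finitely many $d\geq1$.
\end{lemma}

\begin{proof}
Let $\ell$ be the axis of $\tau$ in the Cayley tree of $\Phi$. Its stabilizer is $H$, and distinct translates of $\ell$ intersect in segments of uniformly bounded length. Extend $n_i,b_i$ periodically, and define $g_i$ for $i\in\ZZ$ by $g_0=1$ and $g_i=g_{i-1}\tau^{n_i}b_i$. Pick a vertex $e\in\ell$.

Consider the $g$-invariant path passing successively through the vertices $g_{i-1}e$, $g_{i-1}\tau^{n_i}e$, $g_ie$. It consists alternately of long segments of the lines $g_{i-1}\ell$ and of segments of bounded length. Consecutive lines are distinct, so the backtracking at each junction is bounded in terms of $\tau$ and $B$. For large $n_0$, the axis of $g$ therefore consists of long segments of the lines $g_i\ell$, in order, separated by bounded gaps. These lines are pairwise distinct by convexity. In particular, the axis of $g$ is not a translate of $\ell$, which proves (i).

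A translate of $\ell$ having a long intersection with the axis of $g$ has a long intersection with some $g_i\ell$, and so is equal to it. Thus the sequence $(g_i\ell)_i$ is determined by $g$ up to a shift of the index. If $g'=ygy^{-1}$, then after a cyclic renumbering and a corresponding change of $y$ we have $g'_i=yg_ic_i$ with $c_i\in H$. The equalities $g_{i+r}=gg_i$ and $g'_{i+r}=g'g'_i$ give $c_{i+r}=c_i$. Computing $(g'_{i-1})^{-1}g'_i$, we obtain (ii).

The same bound on backtracking shows that the distance between $\ell$ and $b\tau^da\tau^db\,\ell$ tends to infinity with $d$. (If $a\in H$, write the word as $b\tau^{2d}ab$.) This distance depends only on the double coset, which proves (iii).
\end{proof}

\end{document}
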